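\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\BA}{\mathrm{BA}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fsl}{\mathfrak{sl}_2}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\newcommand{\brmatrix}[1]{\left[\begin{matrix} #1 \end{matrix}\right]}
\newcommand{\smat}[1]{\left[\begin{smallmatrix} #1 \end{smallmatrix}\right]}

\begin{document}
\title[Decay after rearrangement]{Badly approximable numbers of positive entropy decay after rearrangement}
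\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(x)$ be the Lagrange constant of a badly approximable number $x$. We prove that if the partial quotients of $x$ have positive entropy, then the $k$th largest of the numbers $L(nx)$ is $k^{-1+o(1)}$. Thus, outside one set of dimension zero, the trivial bound $L(nx)\ge L(x)/n$ has the correct exponent once the multiples are reordered. We also find, for every function $\psi$, the Hausdorff dimension of the set of badly approximable $x$ with $L(nx)\gg\psi(n)$. It is always zero or one, and a random lattice model decides which. For example, $L(2^nx)\gg\psi_n$ holds on a set of dimension one if $\sum\psi_n$ converges, and of dimension zero otherwise. The main step is to show that the convergents of a number of positive entropy fill a proportion of $\SL_2(\Z/q\Z)$ which is bounded below independently of $q$.
\end{abstract}
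\maketitle

\section{Introduction}
\noindent For $x\in\R$, let
\[
L(x)=\liminf_{q\to\infty}q\dist(qx,\Z),
\]
and let $\BA=\{x:L(x)>0\}$ be the set of badly approximable numbers. Denote the positive rationals by $\Q_+$, and for $r=i/j\in\Q_+$ in lowest terms put $N(r)=ij$. Dividing an approximation of $rx$ by $r$ produces an approximation of $x$, which shows that
\begin{equation}
\label{trivial}
L(rx)\ge L(x)/N(r).
\end{equation}
Bugeaud \cite{Bugeaud} studied how far this inequality is from the truth. Following Broderick, Fishman and Simmons \cite{BFS}, one calls $x\in\BA$ \emph{decaying} if $L(nx)=O(1/n)$ for $n\in\N$. In answer to a question of Bugeaud, they proved that the decaying numbers have full Hausdorff dimension. They also proved that along any prescribed sequence of multipliers, any prescribed rate of decay fails on a winning set; see also Badziahin and Harrap \cite{BH}. In particular $2^nL(2^nx)\to\infty$ on a set of full dimension.

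These results exhibit particular kinds of behavior, and they lead to the following general problem. For $\psi:\Q_+\to[0,\infty)$, write
\[
\BA(\psi)=\{x\in\BA:\text{there is $c>0$ with }L(rx)\ge c\psi(r)\text{ for all }r\in\Q_+\}.
\]

\begin{question}
\label{question}
How many multiples of a badly approximable number can have Lagrange constant at least $\epsilon$? Given $\psi$, what is the Hausdorff dimension of $\BA(\psi)$?
\end{question}

The general upper bounds in the literature are qualitative. Einsiedler, Fishman and Shapira \cite{EFS} proved that $\inf_nL(nx)=0$ for every $x$. Einsiedler and Kleinbock \cite{EK} proved that the exceptions to the $p$-adic Littlewood conjecture, which concerns the multiples $p^nx$, have dimension zero. Badziahin, Bugeaud, Einsiedler and Kleinbock \cite[Problem 3.2]{BBEK} asked whether $L(nx)\to0$ for all $x\in\BA$, and verified this when the sequence of partial quotients is eventually recurrent. Most recently, Aka and Gonen Cohen \cite{AG} showed under a positive entropy assumption that any given pattern of partial quotients occurs in $nx$ for a set of $n$ of positive lower density.

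In this paper we answer the first part of Question \ref{question}, with the sharp exponent, for all $x$ outside an explicit set of dimension zero. We answer the second part for every $\psi$. The proofs use expansion in the groups $\SL_2(\Z/q\Z)$ in place of games and measure rigidity.

\subsection{Main results}
Let $x=[a_0;a_1,a_2,\dots]\in\BA$, and let $b(k)$ be the number of distinct blocks of length $k$ in $a_1a_2\cdots$. The \emph{entropy} of $x$ is
\[
h(x)=\lim_{k\to\infty}\frac{\log b(k)}k=\inf_{k}\frac{\log b(k)}k.
\]
The set $\mathcal Z=\{x\in\BA:h(x)=0\}$ has Hausdorff dimension zero. Indeed, fix $\eta>0$. The expansion of each $x\in\mathcal Z$ is, for some $k$, a concatenation of words from a list of at most $e^{\eta k}$ words of length $k$. There are countably many lists, and each produces a set of dimension at most $\eta/\log2$.

By \cite{BFS}, no rate of decay for $L(nx)$ can hold on all of $\BA\setminus\mathcal Z$. Our first theorem says that this is due to the order in which the multiples are listed.

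\begin{theorem}
\label{theoremdecay}
If $x\in\BA\setminus\mathcal Z$, then as $\epsilon\to0$,
\[
\#\{n\in\N:L(nx)\ge\epsilon\}=\epsilon^{-1+o(1)},\qquad
\#\{r\in\Q_+:L(rx)\ge\epsilon\}=\epsilon^{-1+o(1)}.
\]
In particular, $\sum_nL(nx)^s$ converges if and only if $s>1$.
\end{theorem}

To state the dimension result we need a random model. For a lattice $\Lambda\subset\R^2$, let
\[
\sigma(\Lambda)=\min_{0\ne v\in\Lambda}|v|^2/\operatorname{covol}(\Lambda),
\]
where $|\cdot|$ is the Euclidean norm. Let $\widehat G=\SL_2(\widehat\Z)$ be the inverse limit of the groups $\SL_2(\Z/q\Z)$, with its Haar probability measure. For $r=i/j$ in lowest terms put $\Lambda_r=j\Z\times i\Z$. This lattice contains $N(r)\Z^2$, so for $g\in\widehat G$ we may define
\[
g^{-1}\Lambda_r=\{v\in\Z^2:gv\in\Lambda_r\bmod N(r)\},\qquad\sigma_r(g)=\sigma(g^{-1}\Lambda_r).
\]

\begin{definition}
A function $\psi:\Q_+\to[0,\infty)$ is \emph{admissible} if for almost every $g\in\widehat G$ there is $c>0$ such that $\sigma_r(g)\ge c\psi(r)$ for all $r\in\Q_+$.
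\end{definition}

\begin{theorem}
\label{theoremzeroone}
If $\psi$ is admissible, then $\dim\BA(\psi)=1$. If it is not, then $\BA(\psi)\subset\mathcal Z$, and so $\dim\BA(\psi)=0$.
\end{theorem}

No monotonicity or regularity of $\psi$ is assumed. Admissibility can be tested by series. Call a subset of $\Q_+$ \emph{lacunary} if the ratios of its distinct elements stay away from $1$.

\begin{theorem}
\label{theoremseries}
Let $\psi:\Q_+\to[0,\infty)$.
\begin{itemize}
\item[(i)] If $\sum_r\psi(r)<\infty$, then $\psi$ is admissible.
\item[(ii)] If $\psi$ is admissible, then $\#\{r:\psi(r)\ge\epsilon\}\le\epsilon^{-1+o(1)}$ as $\epsilon\to0$.
\item[(iii)] If $\psi$ has lacunary support, it is admissible if and only if $\sum_r\psi(r)<\infty$.
\item[(iv)] If $\psi$ is supported on the primes, it is admissible if and only if there is $K$ with $\sum_{p:\,\psi(p)\ge K/p}\psi(p)<\infty$.
\end{itemize}
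\end{theorem}

For example, the set of $x\in\BA$ with $L(2^nx)\gg1/(n\log^2n)$ has dimension one, while the set with $L(2^nx)\gg1/(n\log n)$ has dimension zero. Taking $\psi(r)=L(rx)$ on the powers of $p$ gives
\[
\sum_{n\ge0}L(p^nx)<\infty\qquad(x\in\BA\setminus\mathcal Z).
\]
This is a quantitative form of the theorem of Einsiedler and Kleinbock quoted above, and by part (i) it is best possible.

The upper bounds come from a statement about the convergents $p_n/q_n$ of $x$. For even $n$, put
\[
g_n=\brmatrix{p_{n-1}&p_n\\q_{n-1}&q_n}\in\SL_2(\Z).
\]

\begin{theorem}
\label{theoremconvergents}
If $x\in\BA\setminus\mathcal Z$, then the set $S(x)$ of limit points of $(g_n)$ in $\widehat G$ has positive measure. Equivalently, there is $\beta>0$ such that for every $q$, a proportion at least $\beta$ of the elements of $\SL_2(\Z/q\Z)$ occur infinitely often as $g_n\bmod q$.
\end{theorem}

For Lebesgue almost every $x$ the convergents are equidistributed modulo $q$ (see \cite{Borda}), but this gives no information about $\BA$. For quadratic $x$ the set $S(x)$ is null, since it is covered by finitely many two-sided translates of a closed abelian subgroup.

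Here is one application. Let $\mathcal P$ be the set of primes that divide only finitely many $q_n$. Every element of $S(x)$ has lower right entry nonzero modulo each $p\in\mathcal P$, so $S(x)$ has measure at most $\prod_{p\in\mathcal P}(1-\frac1{p+1})$. For $x\in\BA\setminus\mathcal Z$ it follows that $\sum_{p\in\mathcal P}1/p<\infty$, and for every prime $p\notin\mathcal P$ we have
\[
L(x)/p\le L(px)\le1/p.
\]
So the numbers with $nL(nx)\to\infty$ have dimension zero, in contrast with those satisfying $2^nL(2^nx)\to\infty$. Likewise, the badly approximable numbers whose denominators $q_n$ are eventually prime have dimension zero.

Our results concern numbers rather than vectors. They say nothing about the elements of $\mathcal Z$, so they do not settle the $p$-adic Littlewood conjecture or \cite[Problem 3.2]{BBEK} for every $x$.

\section{Expansion}
\label{sectionexpansion}

Write $\Gamma=\SL_2(\Z)$ and $G_q=\SL_2(\Z/q\Z)$. Let $\pi_q$ denote reduction modulo $q$, and let $\Gamma(q)$ be its kernel. Recall that $\pi_q(\Gamma)=G_q$, that $q^3/2\le|G_q|\le q^3$, and that $\Gamma(3)$ is a free group. Matrices carry the operator norm. The \emph{density} of a subset of a finite set is the proportion it occupies, and $A^k$ is the set of products of $k$ elements of $A$. For a measure $\mu$ on a group, put $\tilde\mu(g)=\mu(g^{-1})$.

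We quote three results. The first extends Helfgott's theorem \cite{Helfgott} to squarefree moduli; see also \cite{BGS}.

\begin{theorem}[{\cite[Theorem 3]{Varju}, applied to $G_n$}]
\label{varju}
For every $\epsilon>0$ there are $\delta>0$ and $P$ with the following property. Let $n>1$ be squarefree with no prime factor below $P$. Let $\mu$ be a probability measure on $G_n$ such that $\|\mu\|_2>|G_n|^{-1/2+\epsilon}$, and $\mu(gK)<[G_n:K]^{-\epsilon}$ for all $g$ and all proper subgroups $K$. Then $\|\mu*\mu\|_2<\|\mu\|_2^{1+\delta}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{Bourgain}}]
\label{sumproduct}
For all $\eta,\alpha\in(0,1)$ there are $\epsilon,\delta>0$ with the following property. Let $t$ be a large integer, and let $X\subset\Z/t\Z$ satisfy $|X|<t^{1-\eta}$ and $|\pi_{t_1}(X)|>t_1^\alpha$ for all divisors $t_1>t^\epsilon$ of $t$. Then $|X+X|+|X\cdot X|>t^\delta|X|$.
\end{theorem}

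\begin{lemma}[{\cite[Lemma 15]{Varju}, after \cite{BG}}]
\label{bsg}
There is an absolute constant $C$ with the following property. If $K>2$ and $\mu$ is a symmetric probability measure on a finite group with $\|\mu*\mu\|_2>\|\mu\|_2/K$, then there is a symmetric set $S$ such that
\[
|S|\le K^C\|\mu\|_2^{-2},\qquad|S^3|\le K^C|S|,\qquad\mu*\mu(S)\ge K^{-C}.
\]
\end{lemma}

Let $\|\mu\|_*$ be the norm of convolution by $\mu$ on $\ell^2(\Gamma)$. If $\mu$ is supported on words of length at most $n$ in a fixed finite generating set, then
\begin{equation}
\label{haagerup}
\|\mu\|_*\ll n^2\|\mu\|_2.
\end{equation}
This follows by applying Haagerup's inequality for free groups \cite{Haagerup} on each coset of $\Gamma(3)$.

If a unitary representation $\rho$ of $\Gamma$ factors through some $G_q$, the least such $q$ is its \emph{level}. We write $\rho(\mu)=\sum_g\mu(g)\rho(g)$.

\begin{theorem}
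\label{theoremgap}
For every $c\in(0,1]$ there is $\kappa>0$ with the following property. Let $H\ge2$, and let $\mu$ be a probability measure on $\Gamma$, supported on matrices of norm at most $H$, with $\|\mu\|_*\le H^{-c}$. Then there is $q_0$ such that $\|\rho(\mu)\|\le H^{-\kappa}$ for every irreducible $\rho$ of level greater than $q_0$.
\end{theorem}

The existence of some gap for a fixed $\mu$ is the theorem of Bourgain and Varj\'u \cite{BV}. What we need is that $\kappa$ depends on $c$ alone. We prove this in Section \ref{sectiongap}, following the plan of \cite{BG,BV}. Zhang's preprint \cite{Zhang} treats a similar uniformity problem through a flattening theorem for arbitrary moduli, which we do not use.

We apply Theorem \ref{theoremgap} in the following form. Identify a word $w_1\cdots w_k$ of positive integers, with $k$ even, with the matrix
\[
\brmatrix{0&1\\1&w_1}\cdots\brmatrix{0&1\\1&w_k}\in\Gamma.
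\]
Distinct words give distinct matrices, and $g_{n+k}$ is $g_n$ times the word $a_{n+1}\cdots a_{n+k}$. For a finite set $W$ of such words and a function $f$ on $G_q$, let
\[
T_Wf(g)=\frac1{|W|}\sum_{w\in W}f(gw).
\]

\begin{proposition}
\label{smallsets}
For all $M\in\N$ and $h>0$ there is $\kappa>0$ such that the following holds for all large even $k$. If $W\subset\{1,\dots,M\}^k$ and $|W|\ge e^{hk}$, then there is $\beta>0$ such that
\[
\|T_Wf\|_2\le e^{-\kappa k}\|f\|_2
\]
for every $q$ and every function $f$ on $G_q$ whose support has density at most $\beta$.
\end{proposition}

\begin{proof}
Let $\mu$ be uniform on $W$, and put $H=(M+1)^k$. The elements of $W$ have norm at most $H$, and length at most $Mk$ in the generators $\smat{1&0\\1&1}$ and $\smat{1&1\\0&1}$. For large $k$, \eqref{haagerup} gives $\|\mu\|_*\le e^{-hk/3}$. So Theorem \ref{theoremgap} applies with $c$ depending only on $M$ and $h$. Let $\kappa'$ and $q_0$ be the constants it provides.

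Let $\Pi$ be the orthogonal projection onto the functions that factor through $G_{\gcd(q,q_0!)}$. Under right translation, $\ker\Pi$ contains only irreducible representations of level greater than $q_0$. Hence $\|T_W(f-\Pi f)\|_2\le H^{-\kappa'}\|f\|_2$. The projection $\Pi$ averages over the cosets of a subgroup of index at most $|G_{q_0!}|$, so the Cauchy--Schwarz inequality gives $\|\Pi f\|_2^2\le\beta|G_{q_0!}|\,\|f\|_2^2$. For small $\beta$ we obtain $\|T_Wf\|_2\le2H^{-\kappa'}\|f\|_2$, and we may take $\kappa=\kappa'/2$.
\end{proof}

\section{Proof of Theorem \ref{theoremconvergents}}

Confining a path to a small subset of $G_q$ costs entropy $\kappa$, by Proposition \ref{smallsets}. On the other hand, the expansion of $x$ has nearly as much entropy as the set of all concatenations of its long blocks. Since $\kappa$ does not depend on the block length, these facts are incompatible.

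\begin{proof}[Proof of Theorem \ref{theoremconvergents}]
Let $M$ bound $a_1,a_2,\dots$, put $h=h(x)>0$, and take $\kappa$ from Proposition \ref{smallsets}. Fix a large even $k$ with $b(k)<e^{(h+\kappa)k}$. Let $W$ be the set of blocks of length $k$ in the expansion of $x$. Then $|W|=b(k)\ge e^{hk}$, so the proposition provides $\beta>0$.

By compactness, $S=\pi_q(S(x))$ is the set of residues that $g_n$ takes infinitely often. As $S(x)$ is closed, its measure is the infimum over $q$ of the density of $S$. Suppose that for some $q$ this density is at most $\beta$. Choose an even $n_0$ such that $\pi_q(g_n)\in S$ for all even $n\ge n_0$.

Let $Y_m$ be the number of tuples $(g,w_1,\dots,w_m)\in S\times W^m$ such that $gw_1\cdots w_i\in S$ for all $i\le m$. Here $W^m$ is the Cartesian power. If $\mathbf 1_S$ denotes both the indicator function and multiplication by it, then
\[
Y_m=|W|^m\big\langle\mathbf 1_S,(\mathbf 1_ST_W)^m\mathbf 1_S\big\rangle\le|S|\big(b(k)e^{-\kappa k}\big)^m.
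\]
Each distinct block $a_{n+1}\cdots a_{n+km}$ with even $n\ge n_0$ contributes to $Y_m$. With at most $n_0$ exceptions, every block of length $km-1$ is a prefix or a suffix of such a block. Thus
\[
Y_m\ge\tfrac12\big(b(km-1)-n_0\big)\ge\tfrac12\big(e^{h(km-1)}-n_0\big).
\]
Letting $m\to\infty$ gives $e^{hk}\le b(k)e^{-\kappa k}$, contrary to the choice of $k$.
\end{proof}

\section{Proof of Theorem \ref{theoremzeroone}}

The following lemma relates Lagrange constants to the functions $\sigma_r$.

\begin{lemma}
\label{dictionary}
Let $x$ be irrational with $a_n\le M$ for all $n\ge1$. Let $k$ be even and put $H=(M+1)^k$. Then for every $r\in\Q_+$,
\[
\frac1{8H^2}\liminf_{m\to\infty}\sigma_r(g_{km})\le L(rx)\le2\liminf_{m\to\infty}\sigma_r(g_{2m}).
\]
\end{lemma}

\begin{proof}
For $(P,Q)\in\Lambda_r$ write $E=|Qx-P|$. Substituting $(P,Q)=(jp,iq)$ shows that $L(rx)$ is the lower limit of $|Q|E/N(r)$ as $|Q|\to\infty$, and that we may restrict to $E\le N(r)$. We use the standard bounds $|q_{n-1}x-p_{n-1}|\le1/q_n$ and $|q_nx-p_n|\le1/q_n$.

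Let $v$ be a shortest vector of $g_n^{-1}\Lambda_r$, and let $(P,Q)=g_nv$. Then $|Q|\le\sqrt2|v|q_n$ and $E\le\sqrt2|v|/q_n$, so $|Q|E/N(r)\le2\sigma_r(g_n)$. Since $|v|\le N(r)$, we have $E\to0$ as $n\to\infty$, and therefore $|Q|\to\infty$. This proves the upper bound.

Conversely, let $(P,Q)\in\Lambda_r$ with $Q$ large and $E\le N(r)$. Choose a multiple $n$ of $k$ with $q_n\le\sqrt{Q/E}<q_{n+k}$. Then $n\to\infty$ with $Q$, and $q_{n+k}\le Hq_n$. The coordinates of $g_n^{-1}(P,Q)$ are $q_nP-p_nQ$ and $p_{n-1}Q-q_{n-1}P$. Each has absolute value at most $q_nE+Q/q_n\le2H\sqrt{QE}$. Hence $\sigma_r(g_n)\le8H^2QE/N(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremzeroone}]
Suppose first that some $x\in\BA(\psi)$ lies outside $\mathcal Z$. Each $\sigma_r$ is locally constant, so Lemma \ref{dictionary} gives $\sigma_r(g)\ge L(rx)/2$ for all $g\in S(x)$ and all $r$. By Theorem \ref{theoremconvergents}, the Borel set
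\[
\{g\in\widehat G:\text{there is $c>0$ with }\sigma_r(g)\ge c\psi(r)\text{ for all }r\}
\]
has positive measure. It is invariant under right multiplication by $\Gamma$, because $\sigma_r(g\gamma)\ge\|\gamma\|^{-2}\sigma_r(g)$. A dense subgroup of a compact group acts ergodically on it, so this set has full measure. Thus $\psi$ is admissible.

Now suppose that $\psi$ is admissible, and fix $s\in(\frac12,1)$. We construct subsets of $\BA(\psi)$ whose dimensions come arbitrarily close to being at least $s$.

\emph{Choice of words.} By Jarn\'ik's theorem there is $M$ such that the set $F_M$ of numbers $[0;a_1,a_2,\dots]$ with all $a_n\le M$ has dimension greater than some $s'>s$. Let $q(w)$ be the denominator of $[0;w]$. The cylinder of $w$ has length between $\frac12q(w)^{-2}$ and $q(w)^{-2}$. So for large even $k$, the sum of $q(w)^{-2s'}$ over $w\in\{1,\dots,M\}^k$ is at least $1$. These denominators are at least $2^{(k-1)/2}$ and fall into $O_M(k)$ dyadic ranges. Hence there are $R\ge2^{k/2-2}$ and $W\subset\{1,\dots,M\}^k$ such that $|W|\ge R^{2s}$ and $q(w)\le2R$ for all $w\in W$.

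For large $k$, Proposition \ref{smallsets} with $h=1/4$ gives $\beta>0$ such that
\begin{equation}
\label{quarter}
\|T_W\mathbf 1_U\|_2\le\tfrac14\|\mathbf 1_U\|_2\quad\text{for all $q$ and all $U\subset G_q$ of density at most }\beta.
\end{equation}

\emph{Sets to be avoided.} Enumerate $\Q_+$ as $r_1,r_2,\dots$. By admissibility there is $\theta>0$ such that each of the increasing sets
\[
B_n=\{g\in\widehat G:\sigma_{r_i}(g)<\theta\psi(r_i)\text{ for some }i\le n\}\qquad(n\ge0)
\]
has measure at most $\beta/2$. The set $B_n$ is defined modulo $Q_n=N(r_1)\cdots N(r_n)$. We enlarge it by the usual pruning procedure for expanders. Put $U_0=B_n$ and $U_{t+1}=B_n\cup\{T_W\mathbf 1_{U_t}>\frac12\}$. If $U_t$ has density at most $\beta$, then \eqref{quarter} and Chebyshev's inequality show that $U_{t+1}$ has density at most $\beta/2+\beta/4$. So the sets $U_t$ increase to a set $B_n^*\supset B_n$, defined modulo $Q_n$ and of density at most $\beta$. We have $B_0^*=\varnothing$, and
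\begin{equation}
\label{half}
\text{if $g\notin B_n^*$, then $gw\notin B_n^*$ for at least half of the }w\in W.
\end{equation}

Call a move $g\mapsto gw$ with $w\in W$ a \emph{step}. Given $g\notin B_n^*$, let $U\subset G_{Q_{n+1}}$ be the set of residues that can be reached from $g$ by steps avoiding $B_n^*$. By \eqref{half}, $T_W\mathbf 1_U\ge\frac12$ on $U$. By \eqref{quarter}, $U$ has density greater than $\beta$, so it is not contained in $B_{n+1}^*$. Put $\ell_n=|G_{Q_{n+1}}|$. We conclude that some path of exactly $\ell_n$ steps from $g$ avoids $B_n$ and ends outside $B_{n+1}^*$. Here a shorter path is extended using \eqref{half} for $n+1$.

\emph{The Cantor set.} Build a tree of paths starting at the identity, in stages $n=0,1,2,\dots$. In stage $n$, first take $n\ell_n$ steps, each time allowing $\lceil|W|/2\rceil$ continuations outside $B_n^*$. Then follow a single path of $\ell_n$ steps as above. Each infinite branch spells out the expansion of some $x\in F_M$. For every $n$ we have $g_{km}\notin B_n$ for all large $m$. Lemma \ref{dictionary} gives $L(rx)\ge\theta\psi(r)/(8H^2)$ for every $r$, so $x\in\BA(\psi)$.

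Distribute unit mass equally at each branching. Only $o(m)$ of the first $m$ steps are forced, so a cylinder of generation $m$ has mass at most $(|W|/2)^{-m+o(m)}$. Since $q(ww')\le2q(w)q(w')$, it has length at least $\frac12(4R)^{-2m}$. An interval shorter than this meets at most two cylinders of generation $m$. The mass distribution principle yields
\[
\dim\BA(\psi)\ge\frac{2s\log R-\log2}{2\log(4R)}.
\]
Let $k\to\infty$, and then let $s\to1$.
\end{proof}

\section{Proof of Theorems \ref{theoremseries} and \ref{theoremdecay}}

Let $\tau(N)$ be the number of divisors of $N$, and put $\Xi(r)=\tau(N(r))N(r)^{-1/2}$. Both theorems follow from a second moment inequality.

\begin{proposition}
\label{secondmoment}
\textup{(a)} For all $r\in\Q_+$ and $\epsilon\ge0$, the set $\{g\in\widehat G:\sigma_r(g)<\epsilon\}$ has measure at most $7\epsilon$.

\textup{(b)} If $\psi$ is admissible, there is $C$ such that every finitely supported $\phi$ with $0\le\phi\le\psi$ satisfies
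\begin{equation}
\label{sieve}
\Big(\sum_r\phi(r)\Big)^2\le C\sum_{r,r'}\Xi(r/r')\sqrt{\phi(r)\phi(r')}.
\end{equation}
\end{proposition}

We first deduce the theorems.

\begin{proof}[Proof of Theorem \ref{theoremseries}]
(i) By Proposition \ref{secondmoment}(a), the set of $g$ with $\sigma_r(g)<\theta\psi(r)$ for some $r$ has measure at most $7\theta\sum\psi(r)$. Let $\theta\to0$.

(ii) Let $\mathcal A$ be a set of $n$ rationals on which $\psi\ge\epsilon$, and fix $\eta\in(0,\frac12)$. Dyer and Harman \cite{DH} proved that for any distinct positive integers $m_1,\dots,m_n$,
\[
\sum_{i,j}\frac{\gcd(m_i,m_j)}{\sqrt{m_im_j}}\ll_\eta n^{1+\eta};
\]
see \cite{ABS} for a sharper bound. After clearing denominators, this says that $\sum_{r,r'\in\mathcal A}N(r/r')^{-1/2}\ll_\eta n^{1+\eta}$. We also have $\Xi(r)\ll_\eta N(r)^{-(1-\eta)/2}$. Applying \eqref{sieve} to $\phi=\epsilon\mathbf 1_{\mathcal A}$, and then H\"older's inequality, gives
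\[
\epsilon n^2\ll\sum_{r,r'\in\mathcal A}N(r/r')^{-(1-\eta)/2}\ll n^{(1+\eta)(1-\eta)}n^{2\eta}\le n^{1+2\eta}.
\]
Hence $n^{1-2\eta}\ll_{\psi,\eta}1/\epsilon$, and $\eta$ is arbitrary.

(iii) We have $\Xi(r)\ll N(r)^{-1/4}\le\max(r,1/r)^{-1/4}$. So on a lacunary set, $\sum_{r'}\Xi(r/r')$ is bounded uniformly in $r$. The right side of \eqref{sieve} is then $O(\sum\phi(r))$, which bounds $\sum\phi(r)$ independently of $\phi$. The converse is (i).

(iv) Let $\psi$ be admissible, and let $\phi$ be its restriction to a finite set of primes with $\psi(p)\ge K/p$. Write $\Sigma=\sum\phi(p)$. Then \eqref{sieve} gives
\[
\Sigma^2\le C\Sigma+4C\Big(\sum_p\sqrt{\phi(p)/p}\Big)^2\le C\Sigma+\frac{4C}K\Sigma^2.
\]
With $K=8C$ we get $\Sigma\le2C$. The converse follows from (i), because $\sigma_p(g)\ge1/p$ for all $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremdecay}]
Put $\psi(r)=L(rx)$. Then $x\in\BA(\psi)\setminus\mathcal Z$, so $\psi$ is admissible by Theorem \ref{theoremzeroone}. The upper bounds follow from Theorem \ref{theoremseries}(ii). The lower bounds, and the divergence of $\sum L(nx)$, follow from \eqref{trivial}.
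\end{proof}

For the proof of Proposition \ref{secondmoment}, call $\Lambda'\subset\Lambda$ an \emph{$N$-neighbor} of $\Lambda$ if $\Lambda/\Lambda'$ is cyclic of order $N$. A lattice in $\R^2$ has $\Psi(N)=N\prod_{p\mid N}(1+1/p)$ such sublattices, and each primitive vector lies in exactly one of them. The group $\Gamma$ permutes the $N$-neighbors of $\Z^2$ transitively.

\begin{lemma}
\label{neighbors}
If $\Lambda'$ is a uniformly chosen $N$-neighbor of a fixed lattice $\Lambda$, then
\[
\PP(\sigma(\Lambda')<\epsilon)\le6\epsilon+\sum_{e\mid N}\frac eN\,\mathbf 1\big[\sigma(\Lambda)<\epsilon N/e^2\big].
\]
If $\Lambda=\Z^2$, this probability is at most $7\epsilon$.
\end{lemma}

\begin{proof}
Scale $\Lambda$ to have covolume one. If the disc $|v|^2<y$ contains at least two pairs $\pm v$ of primitive vectors, then it contains at most $\pi y$ pairs, since angularly consecutive ones span triangles of area at least $\frac12$ with disjoint interiors. In all cases it contains at most $\pi y+\mathbf 1[\sigma(\Lambda)<y]$ pairs.

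A shortest vector of $\Lambda'$ has the form $ev$, with $v$ primitive in $\Lambda$ and $e\mid N$. For given $e$ and $v$, we have $ev\in\Lambda'$ exactly when $v$ lies in $\Lambda'+(N/e)\Lambda$, which is a uniformly distributed $N/e$-neighbor. Hence
\[
\PP(\sigma(\Lambda')<\epsilon)\le\sum_{e\mid N}\frac{\pi\epsilon N/e^2+\mathbf 1[\sigma(\Lambda)<\epsilon N/e^2]}{\Psi(N/e)}.
\]
The sum $\sum_{e\mid N}N/(e^2\Psi(N/e))$ is multiplicative in $N$. Its value at $p^a$ is
\[
\frac{1-p^{-a}}{1-p^{-2}}+p^{-a}\le\frac1{1-p^{-2}},
\]
so it never exceeds $\zeta(2)$. Since $\pi\zeta(2)<6$, the first claim follows. For $\Lambda=\Z^2$ the indicator is at most $\epsilon N/e^2$, and $(\pi+1)\zeta(2)<7$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{secondmoment}]
For random $g$, the lattice $g^{-1}\Lambda_r$ is a uniformly distributed $N(r)$-neighbor of $\Z^2$. This gives (a).

For (b), choose $y$ according to Haar measure in a fundamental domain for $\SL_2(\R)/\Gamma$, independently of $g$, and put $\Delta_r=yg^{-1}\Lambda_r$. Fix $r,r'$ and a multiple $q$ of $N(r)N(r')$. Then $yg^{-1}$ defines a Haar random point of $\SL_2(\R)/\Gamma(q)$. So the pair of homothety classes of $\Delta_r$ and $\Delta_{r'}$ has an $\SL_2(\R)$-invariant law. A multiple of $\Lambda_{r'}$ is an $N$-neighbor of $\Lambda_r$, where $N=N(r/r')$, and $\SL_2(\R)$ acts transitively on pairs of classes related in this way. By uniqueness of the invariant probability measure, the pair is distributed as a Haar random lattice together with a uniformly chosen $N$-neighbor of it.

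By Siegel's mean value formula for primitive vectors, $\PP(\sigma(\Delta_r)<\epsilon)\le3\epsilon/\pi$, with equality when $\epsilon\le1$. Lemma \ref{neighbors} therefore gives
\begin{equation}
\label{pair}
\begin{split}
\PP\big(\sigma(\Delta_r)<\epsilon,\ \sigma(\Delta_{r'})<\epsilon'\big)
&\le6\epsilon\epsilon'+\sum_{e\mid N}\frac eN\min\Big(\epsilon,\frac{\epsilon'N}{e^2}\Big)\\
&\le6\epsilon\epsilon'+\Xi(r/r')\sqrt{\epsilon\epsilon'}.
\end{split}
\end{equation}

Since $\psi$ is admissible and $\sigma(\Delta_r)\ge\|y\|^{-2}\sigma_r(g)$, there is $\theta>0$ such that, with probability at least $\frac{11}{12}$, we have $\sigma(\Delta_r)\ge\theta\psi(r)$ for all $r$. Put $\epsilon_r=\theta\phi(r)$, and let $E_r$ be the event $\sigma(\Delta_r)<\epsilon_r$. The union of these events has probability at most $\frac1{12}$. In particular $\epsilon_r<1$, so $\PP(E_r)=3\epsilon_r/\pi$. By the Cauchy--Schwarz inequality and \eqref{pair},
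\[
\frac9{\pi^2}\Big(\sum_r\epsilon_r\Big)^2\le\frac1{12}\sum_{r,r'}\PP(E_r\cap E_{r'})
\le\frac12\Big(\sum_r\epsilon_r\Big)^2+\frac1{12}\sum_{r,r'}\Xi(r/r')\sqrt{\epsilon_r\epsilon_{r'}}.
\]
This implies \eqref{sieve} with $C=1/\theta$.
\end{proof}

\section{Proof of Theorem \ref{theoremgap}}
\label{sectiongap}

Fix $c$, $H$ and $\mu$ as in the theorem. In this section the constants $\delta$ and $C$, and all quantities called \emph{bounded}, depend only on $c$ and on the parameters of the statement being proved. They never depend on $H$ or $q$. The modulus $q$ is assumed to be large in terms of these constants and $H$.

Let $\nu_l$ be the $l$-fold convolution of $\tilde\mu*\mu$. For $R\ge1$ put $l(R)=\lfloor\log R/(2\log H)\rfloor$, so that $\nu_{l(R)}$ is supported on matrices of norm at most $R$. For $A\subset\Gamma$ define
\[
\omega_R(A)=\max_{g\in\Gamma}\nu_{l(R)}(gA).
\]
This is nonincreasing in $R$. Call $A$ \emph{$\delta$-large} if it is symmetric, contains $1$, and satisfies $\omega_R(A)\ge q^{-\delta}$ for $R=q^{1/\delta}$.

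\begin{proposition}
\label{generation}
There are $\delta>0$ and $C$ such that every $\delta$-large set $A$ satisfies $|\pi_q(A^C)|\ge q^{2.9}$.
\end{proposition}

To deduce the theorem we need the standard lower bound for dimensions of representations. Write $E=\smat{0&1\\0&0}$ and $u(t)=1+tE$. Three $\Gamma$-conjugates of $E$ span $\fsl(\Z)$, and the conjugates of $u(1)$ generate $\Gamma$. So the conjugates of $u(p^{m-1})$ generate $\Gamma(p^{m-1})/\Gamma(p^m)$. If $\rho$ has level $p^m$, it follows that some eigenvalue $\zeta$ of $\rho(u(1))$ has order $p^m$. Conjugating by diagonal matrices shows that $\zeta^{a^2}$ is an eigenvalue for every unit $a$, so $\dim\rho\ge p^m/8$. Taking tensor products, an irreducible $\rho$ of level $n$ satisfies
\begin{equation}
\label{dimension}
\dim\rho\ge n^{3/4}\quad\text{if $n$ is large, or if $n$ has no prime factor below }8^4.
\end{equation}

\begin{proof}[Proof of Theorem \ref{theoremgap}]
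Take $\delta$ and $C$ from Proposition \ref{generation}, and let $\theta>0$ be small in terms of them. Let $l\ge l(q^{1/\delta})$, and suppose that $\|\pi_q\nu_{2l}\|_2>q^{-\theta}\|\pi_q\nu_l\|_2$. Let $S$ be the set given by Lemma \ref{bsg} with $K=q^\theta$. Then $\pi_q^{-1}(S\cup\{1\})$ is $\delta$-large. Ruzsa's triangle inequality gives $|S^j|\le(|S^3|/|S|)^{j-2}|S|$ for $j\ge3$. Consequently
\[
q^{2.9}\le|(S\cup\{1\})^C|\le q^{0.2}|S|\le q^{0.4}\|\pi_q\nu_l\|_2^{-2}.
\]
So either $\|\pi_q\nu_l\|_2^2\le q^{-5/2}$, or doubling $l$ divides the norm by at least $q^\theta$. The second alternative can occur at most $2/\theta$ times in succession. Hence the first holds for some $l\le C'\log q/\log H$, with $C'$ bounded.

If $\rho$ is irreducible of level $q$, Plancherel's formula and \eqref{dimension} give
\[
\|\rho(\mu)\|^{4l}=\|\rho(\nu_l)\|^2\le\frac{|G_q|\,\|\pi_q\nu_l\|_2^2}{\dim\rho}\le q^{-1/4}.
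\]
Thus we may take $\kappa=1/(16C')$.
\end{proof}

As in \cite{BV}, we prove Proposition \ref{generation} by treating separately the primes that divide $q$ to a low power and those that divide it to a high power. For the latter, \cite{BV} uses an equidistribution theorem on the torus, whose constants depend on the measure. We use Theorem \ref{sumproduct} instead. The hypothesis on $\|\mu\|_*$ enters only through the next lemma.

\begin{lemma}
\label{pigeonhole}
For $A\subset\Gamma$, let $A[n,R]$ be the set of elements of $A^{-1}A\cap\Gamma(n)$ of norm at most $R^2$. Then $\omega_R(A[n,R])\ge n^{-3}\omega_R(A)$. If $R\ge H^4$, then
\[
|A[n,R]|\ge n^{-3}R^{c/2}\omega_R(A),
\]
and if the right side exceeds $1$, then $A[n,R]$ contains two noncommuting elements.
\end{lemma}

\begin{proof}
Intersect a heaviest translate $gA$ with the support of $\nu_{l(R)}$, and keep the heaviest residue class modulo $n$. The resulting set has mass at least $n^{-3}\omega_R(A)$, and it lies in $g'A[n,R]$ for any one of its elements $g'$. This proves the first claim.

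Let $Z$ be an abelian subgroup of $\Gamma$. Testing the convolution operator on the indicators of F\o lner sets of $Z$ and of their translates by $g$ shows that $\nu_l(gZ)\le\|\nu_l\|_*\le H^{-2cl}$. Hence $\omega_R(Z)\le R^{-c/2}$ for $R\ge H^4$. Apply this to the trivial group, and to the group generated by $A[n,R]$ if that is abelian.
\end{proof}

We will also use two elementary facts. First, $1+nX\mapsto X$ identifies $\Gamma(n)/\Gamma(n^2)$ with the additive group $\fsl(\Z/n\Z)$, compatibly with conjugation. Second, if $x=1+nX\in\Gamma(n)$ and $y=1+n^jY\in\Gamma(n^j)$, then
\begin{equation}
\label{commutator}
xyx^{-1}y^{-1}\equiv1+n^{j+1}[X,Y]\pmod{n^{j+2}}.
\end{equation}
Note that every element of $2\,\fsl(\Z)$ is a sum of three brackets of elements of $\fsl(\Z)$.

\subsection{Low powers}

\begin{lemma}
\label{lowpowers}
For all $\epsilon\in(0,1)$ and $I\in\N$ there are $\delta>0$ and $C$ with the following property. If $A$ is $\delta$-large and $n\le q$ is squarefree, then there is a divisor $m$ of $n$, prime to $6$ and with $n/m\le q^\epsilon$, such that $A^C$ maps onto $G_{m^I}$.
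\end{lemma}

\begin{proof}
Remove from $n$ all primes below a threshold $P$ which is large in terms of $c$, $\epsilon$ and $H$. Their product is at most $q^{\epsilon/3}$. We may assume that the remaining factor, still called $n$, exceeds $1$.

\emph{Step 1: $\pi_n(A)$ has large density.} Let $K$ be a proper subgroup of $G_n$, and let $n_1$ be the product of the primes $p\mid n$ with $\pi_p(K)\ne G_p$. By Dickson's classification, a proper subgroup of $G_p$ is either metabelian or has image $A_4$, $S_4$ or $A_5$ in $\mathrm{PSL}_2(\mathbb F_p)$. In particular, for $p\ge7$ the group $\mathrm{PSL}_2(\mathbb F_p)$ is not a composition factor of any subgroup of $G_{n/p}$. By Goursat's lemma, $K$ contains every factor $G_p$ onto which it projects. Thus $n_1\ge P$ and $[G_n:K]\le n_1^3$.

The same classification shows that the group word
\[
\big[[x^{120},y^{120}],[x^{120},y^{-120}]\big]
\]
is trivial modulo $n_1$ for all $x,y\in K'=\pi_n^{-1}(K)$. It is a nontrivial word of length at most $1920$. Put $R=n_1^{1/4000}$. For $x,y\in K'[3,R]$, the value of the word has norm at most $n_1^{0.96}$, so it is the identity matrix. As $\Gamma(3)$ is free, $x$ and $y$ commute. Lemma \ref{pigeonhole} now gives
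\[
\omega_R(K')\le27R^{-c/2}<[G_n:K]^{-c/27000}.
\]

Put $\epsilon_1=\min(c/27000,\epsilon/100)$. We have shown that for $l\ge l(n)$, the measure $\pi_n\nu_l$ satisfies the coset condition of Theorem \ref{varju} with exponent $\epsilon_1$. The trivial subgroup gives $\|\pi_n\nu_l\|_2^2\le|G_n|^{-\epsilon_1}$. Applying the theorem a bounded number of times, we find a bounded $C_1$ such that $\|\pi_n\nu_l\|_2\le|G_n|^{-1/2+\epsilon_1}$ for $l=l(n^{C_1})$. Take $\delta\le\min(1/C_1,\epsilon/100)$. By the Cauchy--Schwarz inequality, $\pi_n(A)$ has density at least $q^{-2\delta-6\epsilon_1}\ge q^{-\epsilon/12}$.

\emph{Step 2: surjectivity modulo a large divisor.} For $d\mid n$, the fibers of $\pi_n(A)$ over points of $G_d$ are subsets of $G_{n/d}$. Choose $d$ and a fiber $X$ so as to maximize $d^{-1/4}$ times the density of $X$. Then $d\le q^{\epsilon/3}$. Put $n'=n/d$, and let $f$ be the multiple of $\mathbf 1_X$ with mean $1$. In this step norms, convolutions and Fourier coefficients refer to the uniform probability measure.

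By maximality, for each $n_1\mid n'$ the conditional expectation of $f$ on $G_{n_1}$ is at most $n_1^{1/4}$. Hence
\[
\sum_{\rho\text{ of level }n_1}\dim\rho\,\|\hat f(\rho)\|_{\mathrm{HS}}^2\le n_1^{1/4}.
\]
By \eqref{dimension}, each term has $\|\hat f(\rho)\|\le n_1^{-1/4}$. Fourier inversion gives
\[
|f^{*11}-1|\le\sum_{n_1>1}n_1^{1/4}n_1^{-9/4}<1.
\]
So $B=A^{11}$ maps onto $G_{n'}$.

\emph{Step 3: the square of the modulus.} Choose a section $s:G_{n'}\to B$, and put $z(x,y)=s(x)s(y)s(xy)^{-1}\in B^3\cap\Gamma(n')$. We claim that for each $p\mid n'$, the proportion $\eta$ of pairs with $z(x,y)\not\equiv1\pmod{p^2}$ is at least $\frac16$.

Suppose not. We work modulo $p^2$ and use the self-correction argument of \cite{BLR}. Fix $g$, and let $y,y'$ be independent and uniform. With probability at least $1-2\eta$, both $s(gy)=s(gy')s(y'^{-1}y)$ and $s(y)=s(y')s(y'^{-1}y)$ hold, and then $s(gy)s(y)^{-1}=s(gy')s(y')^{-1}$. So $s(gy)s(y)^{-1}$ takes a single value $\varphi(g)$ with probability at least $1-2\eta$. Given $g$ and $g'$, since $6\eta<1$ there is a $y$ with
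\begin{gather*}
\varphi(g)=s(gg'y)s(g'y)^{-1},\qquad\varphi(g')=s(g'y)s(y)^{-1},\\
\varphi(gg')=s(gg'y)s(y)^{-1}.
\end{gather*}
Thus $\varphi$ is a homomorphism, and its restriction to the factor $G_p$ splits $G_{p^2}\to G_p$. But for $p\ge5$, the binomial theorem shows that any lift of $u(1)\in G_p$ has $p$th power $u(p)\ne1$ in $G_{p^2}$. This contradiction proves the claim.

Fix $k$ with $(5/6)^k\le\epsilon/3$. Choosing $k$ pairs at random, we find $z_1,\dots,z_k\in B^3\cap\Gamma(n')$ such that the primes $p\mid n'$ for which all $z_i\equiv1\pmod{p^2}$ have product at most $q^{\epsilon/3}$. Let $m$ be the product of the other primes dividing $n'$. Altogether we have removed a factor of at most $q^\epsilon$ from the original $n$.

Every nonzero element of $\fsl(\mathbb F_p)$ has a conjugate $v$ with lower left entry $v_{21}\ne0$, and
\[
\Ad(u(t+1))v-\Ad(u(t))v-\Ad(u(1))v+v=-2v_{21}tE.
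\]
Since three conjugates of $E$ span, every element of $\fsl(\mathbb F_p)$ is a sum of twelve conjugates of $v$ with a fixed pattern of signs. Conjugating elements in $B$ can be prescribed independently at the primes dividing $m$. So products of $12k$ conjugates of the $z_i^{\pm1}$ by elements of $B$ cover $\Gamma(m)/\Gamma(m^2)$. Finally, $m$ is odd, so \eqref{commutator} and induction show that a bounded power of $A$ covers $\Gamma(m^j)/\Gamma(m^{j+1})$ for each $j<I$. Multiplying these sets and $B$ finishes the proof.
\end{proof}

\subsection{High powers}

\begin{lemma}
\label{highpowers}
For every $J\in\N$ there are $\delta>0$ and $C$ with the following property. If $A$ is $\delta$-large and $s$ is an integer with $q^{1/J}\le s\le q$, then the image of $A^C$ in $G_{s^J}$ has density at least $s^{-300/c}$.
\end{lemma}

\begin{proof}
For small $\delta$, Lemma \ref{pigeonhole} gives an element $x\ne1$ of $A[s,s^{10/c}]$. Write $x=1+tv$, where $t>0$ and $v$ has coprime integer entries. Then $s\mid t$ and $t\le s^{21/c}$. Since $\det x=1$, the matrix $v$ defines an element of $\fsl(\Z/t\Z)$, and this element is nonzero modulo every prime dividing $t$.

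Put $\eta=1/(16J)$ and $\alpha=c/100$, and take $\epsilon$ from Theorem \ref{sumproduct}. Let $R_0=t^{\eta'}$, where $\eta'=\min(\epsilon/400,1/(1400J))$. Since $q^{1/J}\le t\le q^{21/c}$, we may choose $\delta$ so small that
\begin{equation}
\label{mass}
\omega_R(A)\ge R_0^{-c/8}\qquad(1\le R\le t).
\end{equation}

\emph{Step 1: producing scalars.} By Lemma \ref{pigeonhole}, $A[3,R_0]$ contains noncommuting elements $g,g'$. They generate a nonabelian free group, which is Zariski dense in $\SL_2$ and so acts absolutely irreducibly on $\fsl$. Let $\mathcal W$ be the set of words of length at most $8$ in $g^{\pm1},g'^{\pm1}$; these have norm at most $R_0^{16}$. By Burnside's theorem and a dimension count, $\Ad(\mathcal W)$ spans the nine-dimensional algebra $\End(\fsl(\Q))$.

Call an endomorphism of $\fsl(\Z)$ \emph{available} if it is a signed sum of boundedly many operators $\Ad(y)$, with $y$ in a bounded power of $A$. For $y\in\Gamma$ put $a_y=y^2-y^{-2}\in\fsl(\Z)$. The Cayley--Hamilton theorem gives
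\[
\ad(a_y)=2\big(\Ad(y)-\Ad(y^{-1})\big).
\]
For traceless $a,b,z$ we have $[a,[b,z]]=2\tr(ab)z-2\tr(az)b$, and therefore
\begin{equation}
\label{scalar}
\ad(a)\ad(b)\ad(a)=2\tr(ab)\ad(a).
\end{equation}
Fix $a=a_g\ne0$, and let
\[
\mathcal T=\{2\tr(awa_yw^{-1}):w\in\mathcal W,\ y\in A^2\}\cup\{0,\pm1\}\subset\Z.
\]
By \eqref{scalar}, for each $\lambda\in\mathcal T$ there is an available operator $D$ with $D\ad(a)=\lambda\ad(a)$. The same then holds for every integer $\lambda$ obtained from $\mathcal T$ by boundedly many additions and multiplications. For all these $\lambda$, the operator $\lambda\ad(a)$ is available.

\emph{Step 2: the scalars fill an ideal.} Let $t_1>t^\epsilon$ divide $t$, and put $R=t_1^{1/10}\ge R_0^{40}$. By Lemma \ref{pigeonhole} and \eqref{mass}, $|A[3,R]|\ge R^{c/3}$. The map $y\mapsto a_y$ is injective on $\Gamma(3)$. Indeed, $\tr y^2\ge2$ on $\Gamma(3)$, so $a_y$ determines $y^2$, and square roots in a free group are unique. Three of the matrices $w^{-1}aw$ form a basis of $\fsl(\Q)$, so the three corresponding integers $2\tr(awa_yw^{-1})$ determine $y$. For $y\in A[3,R]$, these integers have absolute value at most $16R_0^{36}R^4<t_1/2$. It follows that $|\pi_{t_1}(\mathcal T)|\ge R^{c/9}>t_1^\alpha$.

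Start with $X=\pi_t(\mathcal T)$, and repeatedly replace $X$ by the larger set $(X+X)\cup(X\cdot X)$. By Theorem \ref{sumproduct}, after boundedly many steps $|X|\ge t^{1-\eta}$. Choose $d\mid t$ and $b\in X$ so as to maximize $d^{-1/4}$ times the density of $X$ in the class $b\bmod d$. Then $d\le t^{4\eta}$. Let
\[
X'=\{z\in\Z/(t/d)\Z:b+dz\in X\}.
\]
By maximality, for each $t_1\mid t/d$, every class modulo $t_1$ contains a proportion at most $t_1^{-3/4}$ of $X'$. Let $\chi$ be an additive character of order $t_1$. The Cauchy--Schwarz inequality and Parseval's identity show that the mean of $\chi(zz')$ over $z,z'\in X'$ has absolute value at most $t_1^{1/2}t_1^{-3/4}=t_1^{-1/4}$. Since $\sum_{t_1>1}t_1\cdot t_1^{-12/4}<1$, sums of twelve products $zz'$ cover $\Z/(t/d)\Z$. Hence sums of twelve products of two elements of $X-b$ cover $d^2(\Z/t\Z)$.

\emph{Step 3: filling the Lie algebra.} The algebra $\End(\fsl(\Q))$ is simple, so it is spanned by the operators $\Ad(w)\ad(a)\Ad(w')$ with $w,w'\in\mathcal W$. These have entries $O(R_0^{68})$. Nine of them therefore generate a subgroup of $\End(\fsl(\Z))$ of index $\Delta\le R_0^{700}$. By Steps 1 and 2, every element of $d^2\Delta\End(\fsl(\Z))$ is congruent modulo $t$ to an available operator. Put
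\[
e=\gcd(d^2\Delta,t)\le t^{1/J},\qquad n=te,\qquad f=t/e.
\]
The images of $v$ under these operators cover $e\,\fsl(\Z/t\Z)$. Applying an available operator to $v$ corresponds to multiplying boundedly many conjugates of $x^{\pm1}$. Thus, for every $Y\in\fsl(\Z)$, a bounded power of $A$ contains an element $1+nY'$ with $Y'\equiv Y\pmod f$.

By \eqref{commutator} and induction, for each $j\le J$ and each $Y\in2^{j-1}\fsl(\Z)$, a bounded power of $A$ contains an element $x_j=1+n^jY'$ with $Y'\equiv Y\pmod f$. Choose one such element for each of the at least $(f/2^J)^3$ classes $Y\bmod f$. The products $x_1\cdots x_J$ are distinct modulo $n^{J+1}$, since the factors can be recovered one at a time. Their density in $G_{n^{J+1}}$ is at least
\[
(f/2^J)^{3J}n^{-3J-3}=2^{-3J^2}e^{-6J}n^{-3}\ge t^{-13}\ge s^{-300/c}.
\]
Finally, $s^J\mid n^{J+1}$, and density does not decrease on passing to a quotient.
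\end{proof}

\subsection{Combining the two cases}

\begin{proof}[Proof of Proposition \ref{generation}]
Define integers $1=I_0<I_1<\dots<I_{100}$ as follows. Given $I_i$, let $\delta_i$ be the constant of Lemma \ref{lowpowers} for $I=I_i$ and $\epsilon=1/(100I_i)$. Choose $I_{i+1}>I_i$ with $12/I_{i+1}\le\delta_i/2$ and $1200/(cI_{i+1})\le1/100$. Let $\delta$ be smaller than every $\delta_i/2$, and smaller than the constants of Lemma \ref{highpowers} for $J=I_1,\dots,I_{100}$.

Write $q=\prod p^{m_p}$. For some $i<100$, the prime powers with $I_i<m_p\le I_{i+1}$ have product at most $q^{1/100}$. Put $I=I_i$, $J=I_{i+1}$ and
\[
n=\prod_{1\le m_p\le I}p,\qquad q_2=\prod_{m_p>J}p^{m_p},\qquad s=\lceil q^{1/J}\rceil\prod_{m_p>J}p^{\lceil m_p/J\rceil}.
\]
Then $q^{1/J}\le s\le q^{4/J}$ and $q_2\mid s^J$. By Lemma \ref{highpowers}, a bounded power $A'$ of $A$ has image of density at least $q^{-1/100}$ in $G_{q_2}$.

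By Lemma \ref{pigeonhole}, the set $A^2\cap\Gamma(s)$ is $\delta_i$-large. Apply Lemma \ref{lowpowers} to this set and to $n$, obtaining a divisor $m$ of $n$, and put $q_1=\prod_{p\mid m}p^{m_p}$. Then $q_1q_2\ge q^{0.98}$, and a bounded power $B$ of $A^2\cap\Gamma(s)$ maps onto $G_{q_1}$.

Every element of $G_{q_1}$ is a product of four elementary matrices. Each elementary matrix is a commutator, because $q_1$ is prime to $6$ and $[\operatorname{diag}(2,\frac12),u(t)]=u(3t)$. So the set of products of four commutators of elements of $B$ still maps onto $G_{q_1}$, and it lies in $\Gamma(s^2)$. Repeating this at most $J$ times, we obtain a subset $B'$ of a bounded power of $A$ that maps onto $G_{q_1}$ and lies in $\Gamma(s^J)\subset\Gamma(q_2)$. Therefore
\[
|\pi_q(A'B')|\ge q^{-1/100}|G_{q_1q_2}|\ge\tfrac12q^{2.93}\ge q^{2.9}.\qedhere
\]
\end{proof}

\end{document}
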